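\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\D}{\mathcal{D}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The weak fixed point property without $L_1$]{A Banach space that fails the weak fixed point property and contains no copy of $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Weak fixed point property, nonexpansive mappings, isomorphic copies of $L_1$, cotype, narrow operators, Harris inequality}

\subjclass[2020]{47H10, 47H09, 46B03, 46B20}

\begin{abstract}
Alspach proved in 1981 that $L_1$ fails the weak fixed point property (w-FPP) for nonexpansive mappings. We show that $L_1$ is not the only obstruction to this property, even up to isomorphism. We construct a separable Banach space $X$ which fails the w-FPP and has no subspace isomorphic to $L_1$. In fact, every bounded operator from $L_1$ into $X$ is narrow. The space $X$ also has cotype $q$ for every $q>2$, so it does not contain $c_0$. The fixed point free mapping is given by an explicit formula on a set of increasing functions on the Cantor cube. The absence of $L_1$ is derived from the Harris correlation inequality.
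\end{abstract}

\maketitle

\section{Introduction}

A mapping $T$ on a subset of a Banach space is nonexpansive if $\|Tx-Ty\|\le\|x-y\|$ for all $x,y$ in its domain. The space has the weak fixed point property (w-FPP) if each nonexpansive self-mapping of each nonempty weakly compact convex subset has a fixed point. Requiring this for all nonempty closed bounded convex subsets defines the fixed point property (FPP).

Many sufficient conditions for the w-FPP are known. Among the classical ones are normal structure \cite{Kirk}, being a reflexive subspace of $L_1$ \cite{Maurey}, and having a $1$-unconditional basis \cite{Lin85}. Several conditions that do not depend on the choice of an equivalent norm were added in 2026. OpenAI \cite{OAI} proved that all reflexive spaces have the FPP. The argument was extended in \cite{Tanaka} to give the w-FPP for spaces with the Radon--Nikod\'ym property (see \cite[Section 6]{Barroso}). Barroso \cite{Barroso} obtained the w-FPP for every space isomorphic to a subspace of $c_0$.

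Much less is known about how the property can fail. Alspach \cite{Alspach} found a fixed point free isometry on a weakly compact convex subset of $L_1$, and further mappings on subsets of $L_1$ were later derived from his \cite{BLS,DLT}. As far as we know, every space previously shown to fail the w-FPP contains a copy of $L_1$. In some classes of spaces this is the only possible cause of failure. Dom\'{\i}nguez Benavides and Jap\'on \cite{DJ} proved that a variable Lebesgue space fails the w-FPP exactly when it contains $L_1$ isometrically. Together with Lin \cite{DJL}, they recently proved the parallel statement for the FPP, with $\ell_1$ in place of $L_1$. All these results are consistent with an affirmative answer to the following question:

\medskip

\centerline{\emph{Must a Banach space that fails the w-FPP contain $L_1$ isomorphically?}}

\medskip

\noindent An equivalent norm on a subspace extends to the whole space. So an affirmative answer would identify the spaces that have the w-FPP in every equivalent norm as those not containing $L_1$, and it would include all three of the recent theorems above.

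The purpose of this paper is to show that the answer is negative. Theorem \ref{main} provides a separable Banach space $X$ that fails the w-FPP, has cotype $q$ for all $q>2$, and contains neither $L_1$ nor $c_0$ isomorphically.

\medskip

Section 2 fixes the notation and states the two classical theorems that we use. In Section 3 we define $X$ as the completion of $L_1$ of the Cantor cube under a weaker norm. The norm tests a vector only against bounded functions whose oscillation is controlled by increasing functions. More oscillation is allowed when these increasing functions ignore a long initial segment of coordinates. Letting a norm depend on where a tail begins is an idea familiar from Lin's renorming of $\ell_1$ \cite{Lin08}, where it serves to produce fixed points. The final assembly of the norm is an interpolation in the style of Davis, Figiel, Johnson and Pe{\l}czy\'nski \cite{DFJP}.

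Section 4 contains the fixed point free mapping. It is an average of smooth relatives of Alspach's mapping, one for each coordinate. Averaging with geometric weights was used by Burns, Lennard and Sivek \cite{BLS} for the iterates of Alspach's mapping. Our mappings preserve increasing functions, and for this reason they are nonexpansive in the weaker norm.

Section 5 is the main part of the work. We prove there that every operator from $L_1$ into $X$ is arbitrarily small on some function of modulus one. Spaces that are closely related to $L_1$ and do not contain it were constructed by Talagrand \cite{Talagrand}, for the three-space problem. Our argument is different, and rests on a correlation inequality for increasing functions. In Section 6 we estimate the cotype of $X$ and deduce the main theorem. Section 7 collects some consequences and the questions that the example leaves open.

\section{Preliminaries: the Cantor cube and two classical results}

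All Banach spaces are real. The Lebesgue measure of a set $A\subset[0,1]$ is denoted by $|A|$, and all subsets of $[0,1]$ that we consider are measurable. The symbol $\Ex$ denotes expectation over auxiliary random choices.

\subsection{The Cantor cube}
Let $\Omega=\{-1,1\}^{\mathbb N}$, with the uniform product probability and the coordinatewise order. We write $L_1=L_1(\Omega)$, which is isometric to $L_1[0,1]$, and $r_n(\omega)=\omega_n$. A function $f$ is \emph{increasing} if $f(\omega)\le f(\omega')$ whenever $\omega\le\omega'$. Let $\D$ be the space of real functions on $\Omega$ that depend on finitely many coordinates. It is dense in $L_1$.

Denote by $[\xi,\omega]_n$ the point whose first $n$ coordinates are those of $\xi$ and whose other coordinates are those of $\omega$. For $n\ge0$ put
$$
E_nf(\omega)=\int f([\omega,\xi]_n)\,d\xi,\qquad Q_nf(\omega)=\int f([\xi,\omega]_n)\,d\xi .
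$$
Thus $E_n$ keeps the first $n$ coordinates and $Q_n$ integrates them out. These commuting conditional expectations preserve $\D$ and preserve increasing functions. By density of $\D$, we have $Q_nf\to\int f$ in $L_1$ for every $f\in L_1$.

\subsection{The theorems of Harris and Lyapunov}

\begin{lemma}[Harris \cite{Harris}]\label{harris}
Let $f,g$ be increasing functions on a finite cube $\{-1,1\}^n$ with the uniform probability. Then $\int fg\ge\int f\int g$.
\end{lemma}

The next statement is a special case of Lyapunov's convexity theorem \cite[Theorem 5.5]{Rudin}.

\begin{lemma}\label{lyap}
Given $D\subset[0,1]$ and $g_1,\dots,g_m\in L_1[0,1]$, there is $D'\subset D$ such that $\int_{D'}g_i=\frac12\int_Dg_i$ for all $i$.
\end{lemma}

\section{Admissible pseudometrics: definition and first properties}

We first describe the test functions that define our norm.

\begin{definition}\label{basic}
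Let $n\ge0$. A pseudometric $d\le2$ on $\Omega$, depending on finitely many coordinates of its arguments, is \emph{basic of level $n$} if there is $G\in\D$ such that $G=Q_nG$, $0\le G\le4^n$ and
$$
d(\omega,\omega')\le G(\omega')-G(\omega)\qquad\text{whenever }\omega\le\omega'.
$$
We call $G$ a \emph{majorant} of $d$. A pseudometric is \emph{admissible} if it is a finite convex combination of basic pseudometrics, possibly of different levels.

For $t\ge1$, let $H_t$ be the set of all $h\in\D$ with $|h|\le1$ that are $t$-Lipschitz for some admissible pseudometric.
\end{definition}

A basic pseudometric $d$ of level $n$ does not depend on the first $n$ coordinates. Indeed, if $\omega$ and $\omega'$ differ only in those coordinates, both are at distance zero from $\omega\wedge\omega'$.

The sets $H_t$ are symmetric and increase with $t$. If $d$ and $d'$ are admissible, then $sd+td'$ is $s+t$ times an admissible pseudometric. Hence Lipschitz constants can be added even when they refer to different admissible pseudometrics. For instance, $\varphi h\in H_{s+t}$ whenever $\varphi\in H_s$ and $h\in H_t$.

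\begin{example}\label{ex}
Every increasing $h\in\D$ with $0\le h\le1$ belongs to $H_1$, because $|h(\omega)-h(\omega')|$ is basic of level $0$ with majorant $h$.

The pseudometric $\frac1n\#\{j\le n:\omega_j\ne\omega'_j\}$ is basic of level $0$, with majorant $\frac1{2n}\sum_{j\le n}(1+r_j)$. So every $h$ with $h=E_nh$ and $|h|\le1$ belongs to $H_{2n}$.
\end{example}

\begin{lemma}\label{cond}
If $d$ is admissible, then so is
$$
(E_nd)(\omega,\omega'):=\int d([\omega,\xi]_n,[\omega',\xi]_n)\,d\xi .
$$
If $h\in\D$ is $t$-Lipschitz for $d$, then $E_nh$ is $t$-Lipschitz for $E_nd$. In particular $E_n(H_t)\subset H_t$.
\end{lemma}

\begin{proof}
If $d$ is basic with majorant $G$, then $E_nd$ is basic of the same level with majorant $E_nG$. This gives the first assertion. The second follows by integrating the Lipschitz inequality.
\end{proof}

\begin{definition}\label{space}
For $f\in L_1$ and $t\ge1$ set
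\begin{equation}\label{norm}
p_t(f)=\sup_{h\in H_t}\int hf,\qquad
\|f\|=\Big(\sum_{k=1}^\infty\frac{p_{2^k}(f)^2}{k^2}\Big)^{1/2}.
\end{equation}
We denote by $X$ the completion of $(L_1,\|\cdot\|)$.
\end{definition}

By Example \ref{ex}, each $p_t$ is a norm on $L_1$. Since $p_t(f)\le\|f\|_1$, we have $\|f\|\le2\|f\|_1$. Thus $L_1$ is continuously and injectively included in $X$, the subspace $\D$ is dense in $X$, and $X$ is separable. Moreover,
\begin{equation}\label{compare}
p_1\le p_t\le t\,p_1,\qquad p_t\le k\,\|\cdot\|\quad\text{if }t\le2^k,\ k\ge1 .
\end{equation}
Consequently each $p_t$ extends continuously to $X$, and each $h\in\D$ defines a continuous functional $\la h,\cdot\ra$ on $X$ extending $f\mapsto\int hf$. By continuity, \eqref{norm} and \eqref{compare} hold on all of $X$, with $\la h,x\ra$ in place of the integral. For the second formula in \eqref{norm}, note that $f\mapsto(p_{2^k}(f)/k)_k$ is $1$-Lipschitz from $(L_1,\|\cdot\|)$ into $\ell_2$.

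\section{A fixed point free nonexpansive mapping}

Let
$$
K_0=\Big\{f\in\D:\ f\text{ is increasing},\ |f|\le1,\ \int f=0\Big\},
$$
and let $K$ be the closure of $K_0$ in $L_1$. The set $K$ is convex, closed and uniformly bounded, so it is weakly compact in $L_1$. It is therefore weakly compact in $X$. For $f\in K$ and $n\ge1$ define
\begin{equation}\label{T}
F_nf=Q_nf+r_n\,\frac{1-(Q_nf)^2}{2},\qquad Tf=\sum_{n=1}^\infty2^{-n}F_nf .
\end{equation}
For $f,g\in K$ we have
\begin{equation}\label{diff}
F_nf-F_ng=(1-r_nm)\,Q_n(f-g),\qquad\text{where } m=\tfrac12Q_n(f+g).
\end{equation}
Here $|m|\le1$, and neither $m$ nor $Q_n(f-g)$ depends on $\omega_n$. Hence
\begin{equation}\label{L1}
\|F_nf-F_ng\|_1=\|Q_n(f-g)\|_1 .
\end{equation}

\begin{lemma}\label{free}
The mapping $T$ sends $K$ into $K$ and has no fixed point.
\end{lemma}

\begin{proof}
The functions $s\mapsto s\pm(1-s^2)/2$ are increasing on $[-1,1]$ and fix both endpoints. The one with the plus sign is the larger. So, for $f\in K_0$, the function $F_nf$ is increasing and bounded by $1$ in modulus. It also has mean zero, and thus $F_n(K_0)\subset K_0$. By \eqref{L1}, $F_n(K)\subset K$. Since $K$ is closed and convex, $T(K)\subset K$.

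Suppose that $Tf=f$, and put $f_j=Q_jf$. We have $Q_jF_nf=F_nf$ for $j<n$, and $Q_jF_nf=f_j$ for $j\ge n$. Applying $Q_{j-1}-Q_j$ to the equation $f=Tf$ gives
$$
f_{j-1}-f_j=(1-2^{1-j})(f_{j-1}-f_j)+2^{-j}r_j\frac{1-f_j^2}{2}.
$$
That is, $f_{j-1}-f_j=r_j(1-f_j^2)/4$. Since $f_j\to0$ in $L_1$ and $|f_j|\le1$, the $L_1$-norm of the left side tends to $0$ and that of the right side tends to $1/4$. This is a contradiction.
\end{proof}

The next lemma is the reason for the growing bound $4^n$ in Definition \ref{basic}. The adjoint of the operator in \eqref{diff} enlarges majorants, but it also raises levels.

\begin{lemma}\label{nonexp}
For all $n\ge1$, $t\ge1$ and $f,g\in K$ we have $p_t(F_nf-F_ng)\le p_t(f-g)$.
\end{lemma}

\begin{proof}
By \eqref{L1} we may assume that $f,g\in K_0$. Then the function $m$ in \eqref{diff} belongs to $K_0$ and satisfies $m=Q_nm$. Let $h\in H_t$ be $t$-Lipschitz for a convex combination $\sum_i\lambda_id_i$ of basic pseudometrics, with majorants $G_i$. By \eqref{diff},
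$$
\int h\,(F_nf-F_ng)=\int h'(f-g),\qquad h':=Q_n\big((1-r_nm)h\big).
$$
It suffices to prove that $h'\in H_t$.

For $\omega\in\Omega$, the formula $\pi_\omega(\xi)=2^{-n}(1-\xi_nm(\omega))$ defines a probability on $\{-1,1\}^n$, with $\pi_\omega(\xi)\le2^{1-n}$. We have
$$
h'(\omega)=\sum_\xi\pi_\omega(\xi)\,h([\xi,\omega]_n),
$$
so $|h'|\le1$. Fix $\omega,\omega'$. The probabilities $\pi_\omega$ and $\pi_{\omega'}$ differ only in the bias of the last coordinate. Hence there are random points $\zeta,\zeta'$ with these laws that differ with probability $|m(\omega)-m(\omega')|/2$. Then
\begin{equation}\label{couple}
|h'(\omega)-h'(\omega')|\le t\sum_i\lambda_i\,\Ex\, d_i([\zeta,\omega]_n,[\zeta',\omega']_n).
\end{equation}

If the level of $d_i$ is at least $n$, the expectation equals $d_i(\omega,\omega')$, and we put $d_i'=d_i$. Otherwise we separate the events $\zeta=\zeta'$ and $\zeta\ne\zeta'$ and use $d_i\le2$. The expectation is then at most
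$$
d_i'(\omega,\omega'):=\min\Big\{2,\ 2^{1-n}\sum_\xi d_i([\xi,\omega]_n,[\xi,\omega']_n)+|m(\omega)-m(\omega')|\Big\}.
$$
This is a pseudometric. Since $m$ is increasing, $d_i'$ is basic of level $n$ with majorant $2Q_nG_i+1+m$. Indeed, this function lies between $0$ and $2\cdot4^{n-1}+2\le4^n$.

By \eqref{couple}, $h'$ is $t$-Lipschitz for the admissible pseudometric $\sum_i\lambda_id_i'$.
\end{proof}

\begin{theorem}\label{fails}
The mapping $T:K\to K$ has no fixed point and satisfies $\|Tf-Tg\|<\|f-g\|$ whenever $f\ne g$. In particular, $X$ fails the w-FPP.
\end{theorem}

\begin{proof}
Lemma \ref{nonexp} gives $\|F_nf-F_ng\|\le\|f-g\|$ for every $n$. Since $f-g$ has mean zero, \eqref{L1} shows that $\|F_nf-F_ng\|\to0$. Summing with the weights $2^{-n}$ gives the strict inequality. The rest is Lemma \ref{free}.
\end{proof}

\section{Operators from $L_1$ into $X$}

Until Theorem \ref{narrow} we fix an operator $J:L_1[0,1]\to X$ with $\|J\|\le1$, a set $A\subset[0,1]$ of positive measure, and an integer $L\ge1$. Put
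$$
\eta=(L+4)\,2^{-L}.
$$
We shall find a set $B\subset A$ and a partition of $B$ such that $p_1(Ju)$ is small on average when $u$ takes random signs on the cells.

The first step makes $J$ almost positive, after multiplication by a test function. It uses the slow growth of $p_t$ in \eqref{compare}.

\begin{lemma}\label{positive}
There are $t\ge1$, $h\in H_t$, a set $B\subset A$ of positive measure, and a nonnegative additive set function $\kappa$ on the subsets of $B$, with the following properties. For $D\subset B$ and $\varphi\in\D$ put
$$
x_D=\frac{J1_D}{|B|},\qquad \mu_D(\varphi)=\la\varphi h,x_D\ra .
$$
Then $\kappa(B)\le2\eta$, $\mu_B(1)\le L+4$, and
\begin{equation}\label{dom}
|\la\varphi,x_D\ra|\le\mu_D(|\varphi|)+\kappa(D)\qquad(\varphi\in H_4).
\end{equation}
In particular,
\begin{equation}\label{pos}
\mu_D(\varphi)\ge-\kappa(D)\qquad(\varphi\in H_4,\ \varphi\ge0).
\end{equation}
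\end{lemma}

\begin{proof}
Let $\alpha(t)=\sup\{p_t(J1_D)/|D|:D\subset A,\ |D|>0\}$. This function is nondecreasing, and $\alpha(1+8\cdot2^L)\le L+4$ by \eqref{compare}. So one of the numbers $t=1+8j$, with $0\le j<2^L$, satisfies $\alpha(t+8)-\alpha(t)\le\eta$. Choose $B\subset A$ of positive measure and $h\in H_t$ with $\la h,x_B\ra\ge\alpha(t)-\eta$, and set
$$
\kappa(D)=\alpha(t+8)\frac{|D|}{|B|}-\la h,x_D\ra .
$$
Then $\kappa$ is additive and nonnegative, $\kappa(B)\le2\eta$, and $\mu_B(1)\le\alpha(t)\le L+4$.

Let $\varphi\in H_4$. The functions $(1-|\varphi|)h\pm\varphi$ are bounded by $1$ in modulus. Their increments between $\omega$ and $\omega'$ are at most $|h(\omega)-h(\omega')|+2|\varphi(\omega)-\varphi(\omega')|$. So they belong to $H_{t+8}$, and
$$
\la h,x_D\ra-\mu_D(|\varphi|)\pm\la\varphi,x_D\ra\le\alpha(t+8)\frac{|D|}{|B|}.
$$
This is \eqref{dom}.
\end{proof}

We keep the objects given by this lemma. Note that $\mu_D(\varphi)$ is linear in $\varphi$ and additive in $D$. We next split $B$ repeatedly, so that each splitting is seen essentially by a single block of coordinates of $\Omega$. Write
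$$
\beta_n(D)=\sup_{\varphi\in H_2}|\mu_D(\varphi-E_n\varphi)| .
$$

\begin{lemma}\label{tree}
There is $M\ge1$ such that
\begin{equation}\label{M}
\mu_B(\varphi)\le M\int|\varphi|+\eta\qquad(\varphi\in H_2).
\end{equation}
There are also integers $0\le n_0<n_1<\cdots$ and partitions $\Pp_0=\{B\},\Pp_1,\dots$ of $B$, each obtained by splitting every cell of the previous one in two, such that
\begin{equation}\label{meas}
\sum_{D\in\Pp_k}\beta_{n_k}(D)\le\eta\qquad(k\ge0)
\end{equation}
and
\begin{equation}\label{half}
\mu_D(E_{n_{k-1}}\varphi)=\tfrac12\,\mu_{\widehat D}(E_{n_{k-1}}\varphi)\qquad(k\ge1,\ D\in\Pp_k,\ \varphi\in\D).
\end{equation}
Here $\widehat D$ is the cell of $\Pp_{k-1}$ that contains $D$.
\end{lemma}

\begin{proof}
For $\varphi\in H_2$, both $\varphi h$ and $(E_n\varphi)h$ belong to $H_{t+2}$. To obtain \eqref{M}, take $f\in\D$ with $p_{t+2}(x_B-f)\le\eta$ and put $M=\max\{1,\|f\|_\infty\}$.

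Now let $D\subset B$ and $f\in\D$ be arbitrary. For large $n$ we have $hf=E_n(hf)$, and then $\int(\varphi-E_n\varphi)hf=0$ for all $\varphi$. Hence $\limsup_n\beta_n(D)\le2p_{t+2}(x_D-f)$. By density of $\D$, it follows that $\beta_n(D)\to0$. So, once $\Pp_k$ is given, every large $n_k$ satisfies \eqref{meas}.

Finally, suppose that $\Pp_{k-1}$ and $n_{k-1}$ are given. For each $\varphi\in\D$, the set function $D\mapsto\mu_D(\varphi)$ has a bounded density, because $J$ is bounded. The range of $E_{n_{k-1}}$ is finite-dimensional. Thus Lemma \ref{lyap} splits each cell of $\Pp_{k-1}$ into two sets of equal measure that satisfy \eqref{half}.
\end{proof}

Put $\Delta_k=E_{n_k}-E_{n_{k-1}}$. For an admissible $d$, let
$$
\Lambda(d)=\{\psi\in\D:\ 0\le\psi\le1,\ \psi\text{ is $1$-Lipschitz for }d\}.
$$
This subset of $H_1$ is convex and closed under finite maxima.

The following lemma is where the order of $\Omega$ enters. It finds $L$ consecutive blocks of coordinates on which the martingale differences of all members of $\Lambda(d)$ are simultaneously small. The way in which Lemma \ref{harris} is applied to a function dominated by an increasing one goes back to Newman \cite{Newman}.

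\begin{lemma}\label{run}
There is an integer $N\ge L$ with the following property. For every admissible $d$ there are an integer $l$ with $0\le l\le N-L$ and functions $s_{l+1},\dots,s_{l+L}\in\D$ such that, for $l<k\le l+L$,
$$
M\int s_k\le2\eta\qquad\text{and}\qquad E_{n_{k-1}}|\Delta_k\psi|\le s_k\quad\text{for all }\psi\in\Lambda(d).
$$
\end{lemma}

\begin{proof}
Fix an integer $S\ge2M/\eta$. Put $k_0=0$ and $k_{j+1}=k_j+LR_j$, where $R_j$ is an integer with $R_j\ge(4^{n_{k_j}}M/\eta)^2$. We show that $N=k_S$ works.

Let $d=\sum_i\lambda_id_i$ be a convex combination of basic pseudometrics, and fix a level and a majorant $G_i$ for each $d_i$. The $S$ intervals $[n_{k_j},n_{k_{j+1}})$, $0\le j<S$, are disjoint. So for one of them, say $[a,b)=[n_{k_j},n_{k_{j+1}})$, the $d_i$ with level in $[a,b)$ have total weight at most $1/S$. Let
$$
d^-=\sum\lambda_id_i,\qquad G=\sum\lambda_iG_i,
$$
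where both sums run over the indices of level less than $a$. Then $0\le G\le4^a$, and $d^-(\omega,\omega')\le G(\omega')-G(\omega)$ for $\omega\le\omega'$.

The functions $\Delta_kG$ are orthogonal, so $\sum_k\int(\Delta_kG)^2\le4^{2a}$. The indices $k_j<k\le k_{j+1}$ form $R_j$ groups of $L$ consecutive integers. Hence one of these groups, say $l<k\le l+L$, satisfies
$$
\int(\Delta_kG)^2\le\frac{4^{2a}}{R_j}\le\Big(\frac\eta M\Big)^2\qquad(l<k\le l+L).
$$
For these $k$ define
$$
s_k=\big(E_{n_{k-1}}(\Delta_kG)^2\big)^{1/2}+\frac2S .
$$
The Cauchy--Schwarz inequality and the choice of $S$ give $M\int s_k\le2\eta$.

Let $\psi\in\Lambda(d)$. Write $\omega\sim\omega'$ if the two points agree beyond the first $b$ coordinates. Basic pseudometrics of level at least $b$ vanish on such pairs, so
$$
|\psi(\omega)-\psi(\omega')|\le d^-(\omega,\omega')+\frac2S\qquad(\omega\sim\omega').
$$
It follows that the function $\tilde\psi\in\D$ given by
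$$
\tilde\psi(\omega)=\min\{\psi(\omega')+d^-(\omega,\omega'):\ \omega'\sim\omega\}
$$
satisfies $0\le\psi-\tilde\psi\le2/S$. On each equivalence class, $\tilde\psi$ is $1$-Lipschitz for $d^-$. Therefore $G+\tilde\psi$ and $G-\tilde\psi$ are increasing in the first $b$ coordinates.

Let $l<k\le l+L$, so that $n_k\le b$, and fix the first $n_{k-1}$ coordinates. Then $\Delta_k(G+\tilde\psi)$ and $\Delta_k(G-\tilde\psi)$ are increasing functions of the coordinates in $(n_{k-1},n_k]$, with mean zero. By Lemma \ref{harris} their product has nonnegative mean. In other words,
$$
E_{n_{k-1}}(\Delta_k\tilde\psi)^2\le E_{n_{k-1}}(\Delta_kG)^2 .
$$
Since $|\Delta_k(\psi-\tilde\psi)|\le2/S$, we conclude that $E_{n_{k-1}}|\Delta_k\psi|\le s_k$.
\end{proof}

On each of these $L$ blocks, the members of $\Lambda(d)$ can hardly tell the two halves of a cell apart. The error in the next estimate does not depend on the number of cells.

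\begin{lemma}\label{step}
Let $d$ and $l$ be as in Lemma \ref{run}, and let $l<k\le l+L$. For every family $(\psi_D)_{D\in\Pp_k}$ in $\Lambda(d)$,
$$
\sum_{D\in\Pp_k}\mu_D(\psi_D)\le\frac12\sum_{D\in\Pp_k}\mu_{\widehat D}(\psi_D)+18\eta .
$$
\end{lemma}

\begin{proof}
All sums below run over $D\in\Pp_k$, so each cell of $\Pp_{k-1}$ occurs twice as $\widehat D$. Decompose
$$
\psi_D=(\psi_D-E_{n_k}\psi_D)+E_{n_{k-1}}\psi_D+\Delta_k\psi_D .
$$
By \eqref{meas}, the first terms contribute at most $\eta$. By \eqref{half} and \eqref{meas}, the second terms contribute
$$
\frac12\sum\mu_{\widehat D}(E_{n_{k-1}}\psi_D)\le\frac12\sum\mu_{\widehat D}(\psi_D)+\eta .
$$
It remains to prove that $\sum\mu_D(\Delta_k\psi_D)\le16\eta$.

Put $\varphi_D=(\Delta_k\psi_D)^+$ and $\theta=\max_DE_{n_{k-1}}\varphi_D$. We have $|\Delta_k\psi_D|\le1$. By Lemma \ref{cond}, all the functions $\Delta_k\psi_D$ are $2$-Lipschitz for the admissible pseudometric $d'=\frac12(E_{n_k}d+E_{n_{k-1}}d)$. So $\varphi_D$ and $(\Delta_k\psi_D)^-$ belong to $H_2$. The functions $E_{n_{k-1}}\varphi_D$ are all $2$-Lipschitz for $E_{n_{k-1}}d'$. Hence $\theta\in H_2$, and $\theta-E_{n_{k-1}}\varphi_D$ is a nonnegative member of $H_4$. Also $0\le\theta\le s_k$, so \eqref{M} gives $\mu_B(\theta)\le3\eta$.

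We now apply \eqref{pos} on the sets $D$, $\widehat D\setminus D$ and $\widehat D$, in this order:
\begin{align*}
\mu_D(\Delta_k\psi_D)&\le\mu_D(\varphi_D)+\kappa(D)\\
&\le\mu_{\widehat D}(\varphi_D)+\kappa(\widehat D)\\
&\le\mu_{\widehat D}(E_{n_{k-1}}\varphi_D)+\beta_{n_{k-1}}(\widehat D)+\kappa(\widehat D)\\
&\le\mu_{\widehat D}(\theta)+\beta_{n_{k-1}}(\widehat D)+2\kappa(\widehat D).
\end{align*}
Summing over $D$ gives at most $2\mu_B(\theta)+2\eta+4\kappa(B)\le16\eta$.
\end{proof}

\begin{lemma}\label{signs}
There is a function $u$ with $|u|=1_B$ such that $p_1(Ju)\le\delta_L|B|$, where
$$
\delta_L=(L+4)\,2^{-L/2}+(18L+7)(L+4)\,2^{-L}.
$$
\end{lemma}

\begin{proof}
Let $N$ be given by Lemma \ref{run}. For $\chi\in\{-1,1\}^{\Pp_N}$ put $u_\chi=\sum_{C\in\Pp_N}\chi_C1_C$. Choose $g_\chi\in H_1$ with
$$
\frac{p_1(Ju_\chi)}{|B|}\le\sum_{C\in\Pp_N}\chi_C\la g_\chi,x_C\ra+\eta,
$$
and an admissible $d_\chi$ for which $g_\chi$ is $1$-Lipschitz. Let $\chi$ be uniformly distributed, and set
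$$
d=\Ex\, d_\chi,\qquad\gamma_C=\Ex\,\chi_Cg_\chi .
$$
Then $d$ is admissible and every $\gamma_C$ is $1$-Lipschitz for $d$. Bessel's inequality in the variable $\chi$ gives
\begin{equation}\label{bessel}
\sum_{C\in\Pp_N}\gamma_C(\omega)^2\le1\qquad(\omega\in\Omega).
\end{equation}
Thus $\gamma_C\in H_1$ and $|\gamma_C|\in\Lambda(d)$. By \eqref{dom},
\begin{equation}\label{start}
\frac{\Ex\,p_1(Ju_\chi)}{|B|}\le\sum_{C\in\Pp_N}\la\gamma_C,x_C\ra+\eta\le\sum_{C\in\Pp_N}\mu_C(|\gamma_C|)+3\eta .
\end{equation}

Take the integer $l$ that Lemma \ref{run} associates with $d$. For $D\in\Pp_{l+L}$ let
$$
\psi_D=\max\{|\gamma_C|:\ C\in\Pp_N,\ C\subset D\}.
$$
For $D\in\Pp_k$ with $k=l+L-1,\dots,l$, let $\psi_D$ be the mean of the functions attached to the two halves of $D$. All these functions belong to $\Lambda(d)$. If $D\in\Pp_l$, then $\psi_D(\omega)$ is the mean of $2^L$ numbers $|\gamma_C(\omega)|$ with distinct indices $C$. By \eqref{bessel} and the Cauchy--Schwarz inequality, $\psi_D\le2^{-L/2}$.

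Using \eqref{pos}, then Lemma \ref{step} for $k=l+L,\dots,l+1$, and then \eqref{pos} again, we obtain
\begin{align*}
\sum_{C\in\Pp_N}\mu_C(|\gamma_C|)&\le\sum_{D\in\Pp_{l+L}}\mu_D(\psi_D)+2\eta\\
&\le\sum_{D\in\Pp_l}\mu_D(\psi_D)+(18L+2)\eta\\
&\le2^{-L/2}\mu_B(1)+(18L+4)\eta .
\end{align*}
Together with \eqref{start} and $\mu_B(1)\le L+4$, this gives $\Ex\,p_1(Ju_\chi)\le\delta_L|B|$. So some $u_\chi$ has the required property.
\end{proof}

We can now pass from $p_1$ to the norm of $X$.

\begin{theorem}\label{narrow}
Let $J:L_1[0,1]\to X$ be a bounded operator. For every $A\subset[0,1]$ and every $\varepsilon>0$ there is a function $u$ with $|u|=1_A$ and $\|Ju\|<\varepsilon$.
\end{theorem}

\begin{proof}
We may assume that $\|J\|\le1$ and $|A|>0$. We first prove the statement with $p_1$ in place of the norm. Fix $L$. Take a maximal family of disjoint sets $B_i\subset A$ of positive measure for which there are functions $v_i$ with $|v_i|=1_{B_i}$ and $p_1(Jv_i)\le\delta_L|B_i|$. The family is countable. It covers $A$ up to a null set, since otherwise Lemma \ref{signs} could be applied inside the remainder. So $v=\sum_iv_i$ satisfies $|v|=1_A$ almost everywhere and $p_1(Jv)\le\delta_L$. Since $\delta_L\to0$, the claim follows.

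Now fix an integer $m\ge1$, and split $A$ into sets $A_1,\dots,A_m$ of equal measure. For $x\in X$ let $y(x)=(p_{2^k}(x)/k)_{k\ge1}$, so that $\|y(x)\|_{\ell_2}=\|x\|$. We choose functions $u_i$ with $|u_i|=1_{A_i}$ and integers $0=j_0<j_1<\dots<j_m$ inductively. Given $j_{i-1}$, the claim and \eqref{compare} provide $u_i$ such that the first $j_{i-1}$ coordinates of $y(Ju_i)$ have $\ell_2$-norm at most $m^{-2}$. We then choose $j_i$ so that the coordinates beyond $j_i$ also have $\ell_2$-norm at most $m^{-2}$.

The restrictions of the vectors $y(Ju_i)$ to the intervals $(j_{i-1},j_i]$ are disjointly supported and have norm at most $1/m$. Hence $u=\sum_iu_i$ satisfies $|u|=1_A$ and
$$
\|Ju\|\le\Big\|\sum_{i=1}^my(Ju_i)\Big\|_{\ell_2}\le\frac1{\sqrt m}+\frac2m .
$$
This is less than $\varepsilon$ when $m$ is large.
\end{proof}

\section{Failure of the w-FPP without $L_1$: the main result}

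A Banach space has \emph{cotype $q$} if there is a constant $C$ such that
$$
\Big(\sum_j\|x_j\|^q\Big)^{1/q}\le C\Big(\Ex\Big\|\sum_j\varepsilon_jx_j\Big\|^2\Big)^{1/2}
$$
for every finite family $(x_j)$, where the $\varepsilon_j$ are independent uniform signs. The last ingredient is a cotype estimate. Its proof uses complex Riesz products of the kind employed by Salem and Zygmund \cite{SZ}.

\begin{lemma}\label{cotype}
For all $x_1,\dots,x_n\in X$,
\begin{equation}\label{cot}
\sum_{j=1}^n\|x_j\|^2\le e\,(2+\log_4n)^2\ \Ex\Big\|\sum_{j=1}^n\varepsilon_jx_j\Big\|^2 .
\end{equation}
Consequently, $X$ has cotype $q$ for every $q>2$.
\end{lemma}

\begin{proof}
Let $h_1,\dots,h_n\in H_t$, and let $a_j\ge0$ satisfy $\sum_ja_j^2=1$. For each choice of signs put
$$
h_\varepsilon=e^{-1/2}\operatorname{Im}\prod_{j=1}^n(1+\mathrm i\,\varepsilon_ja_jh_j).
$$
The $j$-th factor has modulus at most $e^{a_j^2/2}$, so $|h_\varepsilon|\le1$. Changing one factor at a time gives
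$$
|h_\varepsilon(\omega)-h_\varepsilon(\omega')|\le\sum_ja_j|h_j(\omega)-h_j(\omega')| .
$$
Since $\sum_ja_j\le\sqrt n$, we get $h_\varepsilon\in H_{t\sqrt n}$. Also $\Ex\,\varepsilon_jh_\varepsilon=e^{-1/2}a_jh_j$. Writing $z_\varepsilon=\sum_j\varepsilon_jx_j$, we obtain
$$
e^{-1/2}\sum_ja_j\la h_j,x_j\ra=\Ex\la h_\varepsilon,z_\varepsilon\ra\le\Ex\,p_{t\sqrt n}(z_\varepsilon).
$$
Taking the supremum over the $h_j$ and the $a_j$, and squaring, yields
$$
\sum_jp_t(x_j)^2\le e\,\Ex\,p_{t\sqrt n}(z_\varepsilon)^2 .
$$
Let $s=\lceil\log_4n\rceil$, so that $\sqrt n\le2^s$. Since $k+s\le(1+s)k$ for $k\ge1$,
$$
\sum_j\|x_j\|^2\le e\,\Ex\sum_{k=1}^\infty\frac{p_{2^{k+s}}(z_\varepsilon)^2}{k^2}\le e\,(1+s)^2\,\Ex\|z_\varepsilon\|^2 .
$$
This proves \eqref{cot}.

Now order the vectors so that their norms decrease, and apply \eqref{cot} to the first $j$ of them. Adding the other signed vectors does not decrease the expectation, by convexity. Therefore
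$$
\|x_j\|\le\sqrt e\,\frac{2+\log_4j}{\sqrt j}\,\big(\Ex\|z_\varepsilon\|^2\big)^{1/2}.
$$
The coefficients on the right are $q$-summable for every $q>2$.
\end{proof}

\begin{theorem}\label{main}
There is a separable Banach space $X$ with the following properties.
\begin{enumerate}
\item $X$ fails the w-FPP.
\item No subspace of $X$ is isomorphic to $L_1$.
\item $X$ has cotype $q$ for every $q>2$. In particular, no subspace of $X$ is isomorphic to $c_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ be the space of Definition \ref{space}. Assertion (1) is Theorem \ref{fails}. By Theorem \ref{narrow} with $A=[0,1]$, no bounded operator from $L_1[0,1]$ into $X$ is bounded below, which gives (2). Assertion (3) follows from Lemma \ref{cotype}, because $c_0$ has no finite cotype.
\end{proof}

\section{Consequences and further remarks}

\textbf{1. Weaker forms of containment of $L_1$.}

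\medskip

Theorem \ref{main} shows that the characterization of the w-FPP in \cite{DJ} does not extend to general Banach spaces, even with isomorphic copies of $L_1$ in place of isometric ones. It cannot be recovered by asking only for an operator on $L_1$ that is bounded below on signs.

Indeed, the function $u$ in Theorem \ref{narrow} can be taken to have mean zero. Split $A$ into $m$ sets of equal measure, and apply the theorem on each of them with tolerance $m^{-2}$. The resulting functions can be added with signs chosen so that the integral of the sum is at most $1/m$ in modulus. Changing the sign of the sum on a set of measure at most $1/(2m)$ then makes the integral zero, and leaves $\|Ju\|\le(1+\|J\|)/m$. Thus every operator from $L_1[0,1]$ into $X$ is \emph{narrow} in the sense of Plichko and Popov \cite{PP}.

\medskip

\textbf{2. The limits of the recent positive theorems.}

\medskip

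The spaces $c_0$ and $L_1$ are the two classical examples without the Radon--Nikod\'ym property. By Theorem \ref{main}, the hypothesis of the fixed point theorem in \cite{Tanaka} cannot be weakened to the absence of both, even if cotype $q$ is assumed for every $q>2$.

Similarly, Barroso \cite[Theorem 6.1]{Barroso} shows that a space with an unconditional basis and no copy of $c_0$ has the w-FPP. There the unconditional basis cannot be replaced by a monotone finite-dimensional decomposition, even if $L_1$ is also excluded. Indeed, by Lemma \ref{cond} the operators $E_n$ extend to contractive finite-rank projections on $X$, and they converge pointwise to the identity because $\D$ is dense. Together with the identity, they form a monotone projection scheme in the sense of \cite{DJL}.

\medskip

\textbf{3. Copies of $\ell_1$.}

\medskip

The space $X$ does contain $\ell_1$. Take disjoint sets $I_j\subset\mathbb N$ with $j+2$ elements, for $j\ge1$, and put
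$$
U_j=\{\omega:\ \omega_i=1\text{ for all }i\in I_j\},\qquad v_j=2^{j+2}1_{U_j}.
$$
For a finite set $F$, the indicator $h_F$ of $\bigcup_{j\in F}U_j$ belongs to $H_1$ by Example \ref{ex}. We have $\la h_F,v_j\ra=1$ for $j\in F$. By independence, $0\le\la h_F,v_j\ra\le1/4$ for $j\notin F$. Given finitely many scalars $c_j$, test with $h_F-h_{F'}$, where $F=\{j:c_j>0\}$ and $F'=\{j:c_j<0\}$. This gives
$$
\frac38\sum_j|c_j|\le\Big\|\sum_jc_jv_j\Big\|\le2\sum_j|c_j| .
$$
So our example does not decide whether every Banach space that fails the w-FPP contains $\ell_1$. Nor does it decide whether every space with an unconditional basis has the w-FPP, a question recorded in \cite{Barroso}.

\end{document}
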